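\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\Vt}{\widetilde V}
\newcommand{\Ht}{\widetilde H}

\title[Classification of blow up rates]{Classification of the blow up rates for the corotational energy critical harmonic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

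\begin{abstract}
We study corotational solutions of the harmonic heat flow from the plane or the disc into a compact surface of revolution. For each integer $L\ge1$, Rapha\"el and Schweyer constructed solutions on the plane which concentrate a harmonic map at the scale
$$\la(t)=c\,(1+o(1))\frac{(T-t)^L}{|\log(T-t)|^{\frac{2L}{2L-1}}}.$$
We prove that \emph{every} solution which blows up in finite time obeys one of these laws, with no assumption on the size, the sign or the shape of the data. We compute the leading term of the profile left at the blow up time, and we show that the data with $L=1$ form an open and dense subset of the blow up data. The list of rates predicted by van den Berg, Hulshof and King is therefore complete, and its first element is generic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The corotational heat flow}

Let $g\in C^\infty(\RR)$ satisfy
\begin{equation}\label{H}
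\left\{\begin{array}{l}
g\ \text{is odd and $2\pi$ periodic},\quad g>0\ \text{on}\ (0,\pi),\\
g'(0)=1,\quad g'(\pi)=-1.
\end{array}\right.
\end{equation}
The metric $du^2+g(u)^2d\theta^2$ defines a smooth compact surface of revolution, the round sphere when $g=\sin$. The map $(r,\theta)\mapsto(u(t,r),\theta)$ solves the harmonic heat flow into this surface when
\begin{equation}\label{eq}
\pa_tu=\pa_r^2u+\frac{\pa_ru}{r}-\frac{f(u)}{r^2},\qquad f=gg',\qquad u_{|t=0}=u_0 .
\end{equation}
We take $r\in I$, where either $I=[0,\infty)$, or $I=[0,1]$ with the boundary condition $u(t,1)=u_0(1)$.

Let $\cD$ be the space of bounded continuous functions $u_0$ on $I$ such that $u_0/r$ is bounded. It contains all smooth corotational maps of finite energy, normalized by $u_0(0)=0$. Seen as a radial function in $\RR^4$, $v=u/r$ solves
\begin{equation}\label{eqv}
\pa_tv-\Delta_{\RR^4}v=\frac{rv-f(rv)}{r^3}=O(|v|^3).
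\end{equation}
Hence each $u_0\in\cD$ generates a unique maximal solution on an interval $[0,T)$, $v$ is smooth for $t>0$, and $T<\infty$ forces $\|v(t)\|_{L^\infty}\to\infty$. The least energy harmonic map $Q$ solves $yQ'(y)=g(Q)$, and we fix its scale by
$$Q(y)=\pi-\frac2y+O(y^{-3})\ \text{ as }y\to\infty,\qquad\text{and we let}\quad\kappa=Q'(0)>0 .$$

\subsection{The blow up problem}

Singularities of the two dimensional flow are caused by the concentration of harmonic maps, as shown by Struwe \cite{Struwe}. Chang, Ding and Ye \cite{CDY} proved that they do occur for \eqref{eq}. Using matched asymptotics, van den Berg, Hulshof and King \cite{BHK} predicted that $u\approx Q(r/\la(t))$ with
\begin{equation}\label{rates}
\la(t)\sim c\,\frac{(T-t)^L}{|\log(T-t)|^{\frac{2L}{2L-1}}},\qquad L\in\mathbb N^*,
\end{equation}
and that $L=1$ is the generic case. Rapha\"el and Schweyer constructed on the plane an open set of data with $L=1$ in \cite{RS1}, and then solutions with any given $L$ in \cite{RS2}. Their data are well prepared perturbations of $Q$. The first rate was obtained without symmetry by D\'avila, del Pino and Wei \cite{DPW}.

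For arbitrary data and $g=\sin$, the geometry of the singularity is understood. Jendrej and Lawrie \cite{JL} proved a bubble decomposition continuously in time. It contains exactly one bubble, by van der Hout \cite{Hout} and Samuelian \cite{Sam} on the disc and by T.~Kim \cite{Kim} on the plane. Much less is known about the scale of this bubble. Angenent, Hulshof and Matano \cite{AHM} obtained $\la=o(T-t)$ on the disc. For almost holomorphic maps without symmetry, Song and Waldron \cite{SW} proved $\la=O(T-t)$, and He, Li and Song \cite{HLS} gained a factor $|\log(T-t)|^{-1/2}$.

In higher equivariance classes solutions are global, and their scales have been classified by K.~Kim and Merle \cite{KM} and by Jeong and T.~Kim \cite{JK}. The corresponding question for \eqref{eq} is left open in \cite{Kim,JK}.

\subsection{Statement of the results}

We answer this question for finite time singularities by proving the converse of the main theorem of \cite{RS2}.

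\begin{theorem}[Classification of the blow up rates]\label{thm1}
Let $g$ satisfy \eqref{H}. Let $u_0\in\cD$ be such that the solution of \eqref{eq} blows up at a time $T<\infty$. After replacing $u$ by $-u$ if necessary,
\begin{equation}\label{deflambda}
\la(t)=\frac{\kappa}{\pa_ru(t,0)}
\end{equation}
is positive near $T$, and there exist $L\in\mathbb N^*$ and $c>0$ with the following properties.

\noindent{\rm(i) Quantized rate:} as $t\to T$,
\begin{equation}\label{law}
\la(t)=c\,\frac{(T-t)^L}{|\log(T-t)|^{\frac{2L}{2L-1}}}\left[1+O\left(\frac{\log|\log(T-t)|}{|\log(T-t)|}\right)\right].
\end{equation}
{\rm(ii) Asymptotic profile:} $u(t,r)-Q(r/\la(t))$ is uniformly Lipschitz in $r$ and converges locally uniformly to a function $u^*$ as $t\to T$. Its gradient converges in $L^2_{loc}$, and in $L^2$ if the energy is finite. As $r\to0$,
\begin{equation}\label{body}
u^*(r)=(c+o(1))\,\frac{(-1)^{L-1}(2L-1)}{2^{2L-1}(L-1)!}\,\frac{r^{2L-1}}{|\log r^2|^{\frac1{2L-1}}}.
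\end{equation}
{\rm(iii) Nodal characterization of $L$:} for each small $r_2>0$ and all $t$ close enough to $T$, the function $\pa_ru-g(u)/r$ has exactly $L-1$ zeros in $(0,r_2]$.
\end{theorem}

Let $\cB\subset\cD$ be the set of data which blow up in finite time, and $\cB_L$ the set of those with index $L$.

\begin{theorem}[Genericity of the first rate]\label{thm2}
{\rm(i)} $\cB_1$ is open in $\cD$ for the uniform norm.

\noindent{\rm(ii)} Let $\zeta\ge0$, $\zeta\not\equiv0$, be smooth with compact support in the interior of $I$. For every $u_0\in\cD$, the set $\{s\in\RR:\ u_0+s\zeta\in\cB\setminus\cB_1\}$ has Lebesgue measure zero. If $u_0\in\cB$, then $u_0+s_n\zeta\in\cB_1$ along a sequence $s_n\to0$. In particular, $\cB_1$ is dense in $\cB$.
\end{theorem}

{\it Comments on the results:}

\smallskip
{\it 1. Optimality.} On the plane every $L$ occurs by \cite{RS2}, and then every $c$ by scaling. Thus \eqref{rates} is exactly the list of finite time blow up rates. All solutions satisfy $\la(t)\lesssim(T-t)|\log(T-t)|^{-2}$, which is the sharp form of the bound of \cite{AHM}, and none collapses faster than all powers of $T-t$.

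\smallskip
{\it 2. The asymptotic profile.} A relation between $L$ and the Sobolev regularity of $u^*$ was observed in \cite{RS1,RS2} for the solutions built there. By \eqref{body}, both $L$ and $c$ can always be read off from $u^*$.

\smallskip
{\it 3. On the number of bubbles.} The one bubble theorems \cite{Hout,Sam,Kim} concern the round sphere. We need this property under \eqref{H} alone and in a pointwise form, so we prove it in Proposition \ref{onebubble}.

\smallskip
{\it 4. What is not addressed.} We do not prove that $\cB_L$ is a manifold of codimension $L-1$ for $L\ge2$. Theorem \ref{thm2} concerns corotational perturbations only.

\medskip
\noindent{\bf Notations:} We let $\Delta=\pa_r^2+r^{-1}\pa_r$, $\Lambda=y\pa_y$ and
$$y=\frac r{\la(t)},\qquad\tau=-\log(T-t),\qquad\rho=\frac r{\sqrt{T-t}}.$$
We fix a smooth nonincreasing cut off $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The $L^1$ norm is that of radial functions on $\RR^2$. We write $A\simeq B$ when $A\lesssim B\lesssim A$. Implicit constants may depend on $g$ and $u$, but not on time, nor on the auxiliary linear solutions denoted by $p$.

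\subsection{Strategy of the proof}

We first describe the argument formally.

\smallskip
\noindent\emph{(i) A heat equation with a hole.} The quantity $q=\pa_ru-g(u)/r$ solves a two dimensional linear heat equation whose potential acts like an absorbing disc of radius $\la(t)$. This variable is the corotational form of $\bar\pa u$. It is central in \cite{GNT}, and its boundedness is the starting point of \cite{SW}. We bound it with barriers which require almost no regularity of $\la$.

\smallskip
\noindent\emph{(ii) Selection of a mode.} In self similar variables the disc has capacity $O(1/\tau)$, so the equation is a perturbation of the Ornstein--Uhlenbeck flow. The same picture underlies the melting solutions of Had\v zi\'c and Rapha\"el \cite{HR}. A dichotomy in the spirit of \cite{FK,MZ} shows that either $q$ decays faster than all exponentials, or $q\approx a(\tau)\phi_k(\rho)$ for a Laguerre polynomial $\phi_k$. We exclude the first case by counting zeros, an idea which goes back to Henry \cite{Henry}. Zero counting is also the basis of Mizoguchi's classification of supercritical type II rates \cite{Mizo}.

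\smallskip
\noindent\emph{(iii) The modulation equations.} Let $\ell\approx\log(\sqrt{T-t}/\la)$. Near the disc $q\approx a\ell^{-1}\log y$, and the flux $a/\ell$ drives both parameters:
$$\la_t\approx-\frac a{2\ell},\qquad a_\tau\approx-ka-\frac a{2\ell}.$$
Since $\la$ vanishes exactly at time $T$, we get $a>0$ and $2\ell\approx(2k+1)\tau$. Integration gives \eqref{law} with $L=k+1$.

\smallskip
\noindent\emph{(iv) Genericity.} We use ordered families of data, as Matano and Merle \cite{MM} do for the supercritical heat equation. When $L\ge2$, the blow up time has an infinite one sided derivative along the family, and this can only happen on a null set.

\smallskip
Section \ref{sec2} contains the analysis near the bubble, and Section \ref{sec3} the selection of the mode. The two theorems are proved in Sections \ref{sec4} and \ref{sec5}. The barriers are built in Appendix \ref{appA}, and Appendix \ref{appB} collects the parabolic tools.

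\section{The one bubble regime}\label{sec2}

In this section we show that exactly one bubble forms, and we estimate the flow near it. From now on $T<\infty$. The multiples of $\pi$ solve \eqref{eq}, so $u$ is bounded by comparison. Parabolic regularity at scale $\min(r,1)$ then gives
\begin{equation}\label{smooth}
|\pa_t^i\pa_r^ju|\lesssim_{i,j}\min(r,1)^{-2i-j}\qquad\text{for }T/2\le t<T .
\end{equation}
In particular $u$ extends smoothly to $t=T$ for $r>0$.

\subsection{The Bogomol'nyi variable}

Let $q=\pa_ru-g(u)/r$. Then \eqref{eq} reads
\begin{equation}\label{ut}
\pa_tu=\pa_rq+\frac{1+g'(u)}r\,q .
\end{equation}
Applying $\pa_r-g'(u)/r$, we obtain
\begin{equation}\label{eqq}
\cL q=0,\qquad\cL=\pa_t-\Delta+W,\qquad W=\frac{(1+g'(u))^2-g''(u)\,r\pa_ru}{r^2}.
\end{equation}
For $0<t<T$, both $q/r^2$ and $W-4/r^2$ are smooth functions of $(t,r^2)$. We call $p$ a \emph{regular solution} if $\cL p=0$ and $p/r^2$ is a smooth function of $(t,r^2)$. In that case
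\begin{equation}\label{six}
\left(\pa_t-\Delta_{\RR^6}+W-\frac4{r^2}\right)\frac p{r^2}=0 .
\end{equation}
On compact time intervals $W$ is bounded from below. Hence $\cL$ satisfies the maximum principle, with $r=0$ counted as a part of the parabolic boundary.

For $u=Q$, the operator $-\Delta+W$ is the conjugate Hamiltonian of \cite{RS2}:
$$\Ht=AA^*=-\Delta+\frac{\Vt}{y^2},\qquad A=-\pa_y+\frac{g'(Q)}y,\qquad A^*=\pa_y+\frac{1+g'(Q)}y .$$
Here $\Vt=(1+g'(Q))^2-g''(Q)\Lambda Q$ is $4+O(y^2)$ at the origin and $O(y^{-2})$ at infinity. Note that $\Lambda Q=g(Q)\simeq y/(1+y^2)$ and $A\Lambda Q=0$. The kernel of $\Ht$ is spanned by $1/(y\Lambda Q)$ and by
$$J(y)=\frac1{2y\Lambda Q}\int_0^y(\Lambda Q)^2x\,dx>0,\qquad A^*J=\frac12\Lambda Q .$$
We have $J\sim\kappa y^2/8$ at the origin, $|\Lambda J|\lesssim J$, and
\begin{equation}\label{Jinf}
J=\log y+O(1),\qquad\int_0^y\Vt J\,\frac{dx}x=\Lambda J=1+O\left(\frac{\log y}{y^2}\right)\qquad\text{as }y\to\infty .
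\end{equation}
A solution of $\Ht h=-F$ is given by
$$h=\mathcal IF=J(y)\int_0^y\frac{dx}{xJ(x)^2}\int_0^xF(z)J(z)z\,dz .$$
In particular $J_1=\mathcal IJ$ satisfies $\Ht J_1=-J$ and $|J_1|+|\Lambda J_1|\lesssim y^2J$.

By \eqref{ut}, $\pa_t\pa_ru(t,0)=4\lim_{r\to0}q/r^2$. Whenever \eqref{deflambda} defines a positive $\la$, this is the exact modulation equation
\begin{equation}\label{mod}
-2\la_t=\lim_{r\to0}\frac{q(t,r)}{J(y)} .
\end{equation}

\subsection{Barriers}

We measure the distance to a bubble by the scale invariant quantity
$$d(t,r)=|\la\la_t|+|u-Q(y)|+|rq|+(\la^2+r^2)\left|W-\frac{\Vt(y)}{r^2}\right| .$$

\begin{definition}[$\e$-bubbles]
We say that $u$ is an $\e$-bubble on $[t_1,t_2]\times[0,R]$ if $0<\la\le\e R$ and $d\le\e$ on this cylinder.
\end{definition}

The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}[Barriers]\label{barriers}
{\rm(i)} There exist $\e_0,c_0>0$ and a smooth function $P\ge1$ on $\RR$, constant outside a compact set, such that every $\e_0$-bubble satisfies
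\begin{equation}\label{super}
\cL[P(u)]\ge c_0\left((\pa_ru)^2+r^{-2}\mathbf 1_{r\le\la}\right).
\end{equation}
{\rm(ii)} Let $0<\alpha<1$. There exist $\e_\alpha\in(0,\e_0]$, $c_\alpha>0$ and a smooth $\psi>0$ on $(0,\infty)$, with $\psi/J\to1$ at the origin and $\psi=y^\alpha$ for $y\ge1/\e_\alpha$, such that every $\e_\alpha$-bubble satisfies
\begin{equation}\label{sub}
\cL S\le-c_\alpha\frac S{\la^2+r^2},\qquad S=\la^\alpha\psi(y).
\end{equation}
\end{lemma}

\begin{lemma}[Mean value inequality]\label{meanvalue}
Let $p$ be a regular solution on a cylinder $[t-R^2/10,t]\times[0,R]$, contained in a cylinder where $u$ is an $\e_0$-bubble. Then, with $C=C(g)$,
$$\sup_{r\le R/2}|p(t,r)|\le\frac C{R^4}\int_{t-R^2/10}^t\int_0^R|p|\,r\,dr\,dt' .$$
\end{lemma}

\begin{proof}
Let $h=p/P(u)$, $B=\pa_r\log P(u)$ and $G=\cL[P(u)]/P(u)$. By \eqref{super}, $G\ge c_1B^2$ for some $c_1>0$. If $m$ is an even integer with $(m-1)c_1\ge1$, then
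$$(\pa_t-\Delta)h^m=mh^{m-2}\left[2Bh\,\pa_rh-Gh^2-(m-1)(\pa_rh)^2\right]\le0 .$$
So $h^m$ is a nonnegative subsolution of the heat equation in $\RR^2$. The local $L^\gamma\to L^\infty$ estimate for such functions holds for all $\gamma>0$, and we use it with $\gamma=1/m$.
\end{proof}

The following estimate is a version for $q$ of the mechanism of \cite{CDY}. No sign is assumed inside the cylinder.

\begin{lemma}[Lower bound on the speed]\label{speed}
Let $0<\alpha<1$ and $K\ge1$. There exists $s_0=s_0(\alpha,K)$ with the following property. Let $u$ be an $\e_\alpha$-bubble on $\cC=[t_1-s_0R^2,t_1]\times[0,R]$. Assume that for some $b>0$ and $\sigma=\pm1$,
$$|q|\le Kb\ \text{ on }\cC,\qquad\sigma q\ge b\ \text{ on }\cC\cap\{r=R\}.$$
Then $-2\sigma\la_t\ge b\,(\la/R)^\alpha$ at time $t_1$.
\end{lemma}

\begin{proof}
By scaling we take $R=1$, so that $S(t,1)=1$ and $S\le C_\alpha$. Let $\theta(t)=(K+C_\alpha)(t_1-t)^2/s_0^2$. Then $S-\theta P(u)\le\sigma q/b$ on the parabolic boundary of $\cC$, and
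$$\cL[S-\theta P(u)]\le-c_\alpha\frac S{\la^2+r^2}-c_0\frac\theta{r^2}\mathbf 1_{r\le\la}+\frac{C_{\alpha,K}}{s_0}\sqrt\theta .$$
For $r\ge\la$ we have $S/r^2\gtrsim r^{\alpha-2}\ge1\gtrsim\sqrt\theta$. For $r\le\la$ we have $S/\la^2\gtrsim r^2$ and $r^2+\theta/r^2\ge2\sqrt\theta$. The constants depend only on $g,\alpha,K$, so the right hand side is nonpositive when $s_0$ is large. The maximum principle gives $\sigma q\ge bS$ at time $t_1$, and we conclude from \eqref{mod}.
\end{proof}

\subsection{Reduction to one bubble}

\begin{proposition}[One bubble]\label{onebubble}
After replacing $u$ by $-u$ if necessary, $\la(t)$ is positive near $T$ and tends to $0$, and $d(t,r)\to0$ as $(t,r)\to(T,0)$. In particular $u(T,0^+)=\pi$.
\end{proposition}

\begin{proof}
{\bf step 1} Rescaled limits. The energy identity on $[0,\frac12]$ and \eqref{smooth} give
$$\sup_{T/2\le t<T}\int_0^{1/2}\Big[(\pa_ru)^2+\frac{g(u)^2}{r^2}\Big]r\,dr+\int_{T/2}^T\int_0^{1/2}(\pa_tu)^2r\,dr\,dt<\infty .$$
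Let $t_n\to T$, $r_n\to0$ and $u_n(s,x)=u(t_n+r_n^2s,r_nx)$. By \eqref{smooth}, a subsequence converges in $C^\infty_{loc}((-\infty,0]\times(0,\infty))$. Both integrals above are scale invariant, so the limit $U$ is stationary and has finite energy. We call it a limit at scale $r_n$.

The quantity $(xU')^2-g(U)^2$ is constant, hence zero. Thus either $U$ is a constant in $\pi\ZZ$, or $U$ is a \emph{kink}: it solves $xU'=\pm g(U)$, joins two consecutive multiples of $\pi$, and crosses $\frac\pi2+\pi\ZZ$ once, transversally. Since the sequences are arbitrary,
\begin{equation}\label{soft}
|r^2\pa_tu|+|(r\pa_ru)^2-g(u)^2|\to0\qquad\text{as }(t,r)\to(T,0).
\end{equation}

{\bf step 2} The scales. The function $u(T)$ has finite energy near the origin, so it has there a limit in $\pi\ZZ$. Choose $\bar r$ small and then $\bar t$ close to $T$. By \eqref{soft}, all crossings of $\frac\pi2+\pi\ZZ$ by $u(t)$ in $[\bar t,T)\times[0,\bar r]$ are transversal, and none occurs at $r=\bar r$. They therefore form smooth curves $\mu_1(t)<\dots<\mu_N(t)$, which tend to $0$ as $t\to T$. Moreover
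\begin{equation}\label{muslow}
\mu_j\mu_j'=-\frac{r^2\pa_tu}{r\pa_ru}(t,\mu_j)\to0 .
\end{equation}
A limit at scale $r_n$ is a kink if and only if $r_n\simeq\mu_j(t_n)$ for some $j$. A kink has a single crossing, so $\mu_j/\mu_{j+1}\to0$.

If $N=0$, comparison gives $|u|\le Q(r/\mu)$ on $[\bar t,T)\times[0,\bar r]$ for a small constant $\mu$, and there is no blow up. So $N\ge1$, and we choose the sign of $u$ so that $u(t,\mu_1)=\pi/2$. If $N=1$, we set $\mu_2=\bar r$.

{\bf step 3} The innermost bubble. We have $|u|<\frac\pi2$ for $r<\mu_1$, and $|u-\pi|<\frac\pi2$ for $\mu_1<r<\mu_2$. Hence limits at scales $r_n\ll\mu_1$ vanish, and limits at scales $\mu_1\ll r_n\ll\mu_2$ equal $\pi$. The limit at scale $\mu_1$ is $Q(y_0x)$, where $Q(y_0)=\pi/2$.

The first of these facts and \eqref{muslow} allow us to apply Lemma \ref{epsreg} near $x=0$ when $r_n=\mu_1(t_n)$. Thus $u_n/x\to Q(y_0x)/x$ in $C^\infty_{loc}((-\infty,0]\times\RR^4)$. This gives $\la\sim\mu_1/y_0$, $\la\la_t\to0$, and $d\to0$ for bounded $y$. In the zone $\mu_1\ll r\ll\mu_2$ we have $(u,r\pa_ru)\to(\pi,0)$, hence $r^2W\to0$. We conclude that
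\begin{equation}\label{dsmall}
d(t,r)\to0\qquad\text{as }t\to T,\ \ r/\mu_2(t)\to0 .
\end{equation}

{\bf step 4} Proof of $N=1$. Assume $N\ge2$ and take $r_n=\mu_2(t_n)$. The limit is a kink with $U(0^+)=\pi$. Since $g'(\pi)=-1$, it solves $xU'=-g(U)$. Denote by $q_n,\la_n$ the quantities associated with $u_n$. Then, locally uniformly in $s\le0$ and $x>0$,
$$q_n\to-\frac{2g(U)}x\ne0,\qquad\la_n\to0 .$$
By \eqref{muslow} and \eqref{dsmall}, there is $\eta>0$ such that for each $s_1>0$, $u_n$ is an $\e_{1/2}$-bubble on $[-s_1,0]\times[0,2\eta]$ when $n$ is large. There $|q_n|\lesssim1/x$, so Lemma \ref{meanvalue} gives $|q_n|\lesssim1/\eta$ for $x\le\eta$. We may thus use Lemma \ref{speed} with $\alpha=\frac12$, $R=\eta$, and $\sigma,b,K$ independent of $n$. It yields $-\sigma\pa_s\sqrt{\la_n}\ge c_1>0$ on $[-1,0]$, which contradicts $\la_n\to0$. So $N=1$, and \eqref{dsmall} is the claim.
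\end{proof}

\subsection{Estimates in the inner zone}

We decrease $\e_0$ if needed, and fix $r_0<1$ and $t_0\in[T/2,T)$ such that $u$ is an $\e_0$-bubble on
$$\Omega=[t_0,T)\times[0,r_0].$$
Comparison with multiples of $P(u)$ in $\Omega$, and \eqref{smooth} outside, give
\begin{equation}\label{qbounded}
|q|\lesssim1,\qquad\cL[P(u)]\ge-C\qquad\text{on }[t_0,T)\times I .
\end{equation}

\begin{lemma}[Control of $u$ by $q$]\label{ubyq}
Let $R\ge2\la(t)$, and assume that $|q|\le b$ on $[t-\la(t)^2,t]\times[0,R]\subset\Omega$. Let $\xi=u-Q(y)$. Then at time $t$ and for $r\le R$,
\begin{gather}
|\la_t|+\frac{|\xi|}r+|\pa_r\xi|\lesssim b,\label{xi}\\
\left|W-\frac{\Vt(y)}{r^2}\right|+\frac{|f'(u)-f'(Q(y))|}{r^2}\lesssim\frac{b\la}{\la^2+r^2}+b^2.\label{pot}
\end{gather}
\end{lemma}

\begin{proof}
After rescaling by the number $\la(t)$, equation \eqref{six} has a bounded potential on $[-1,0]\times\{y\le2\}$. Since $y^{-2}\in L^2_{loc}(\RR^6)$, interior estimates give
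\begin{equation}\label{qorigin}
|q|+|r\pa_rq|\lesssim by^2\qquad\text{for }y\le1 .
\end{equation}
With \eqref{mod}, this bounds $\la_t$.

Next, $\xi=O(r^3)$ at the origin by \eqref{deflambda}, and
$$\pa_r\xi=\frac\gamma r\xi+q,\qquad\gamma=\int_0^1g'(Q+s\xi)\,ds .$$
The function $\gamma$ is bounded, at most $2$ for small $y$, and negative for large $y$. Hence $\exp\int_{r'}^r\gamma\frac{dx}x\lesssim1+(\la/r')^2$ for $r'\le r$. Variation of constants and \eqref{qorigin} give $|\xi|\lesssim br$, and \eqref{xi} follows.

Finally $|g''|+|f''|\lesssim|g|$ by \eqref{H}. So the gradient of $(u,z)\mapsto(1+g'(u))^2-g''(u)z$ is $O(|g(u)|+|z|)$, and the left hand side of \eqref{pot} is $O(r^{-2}(\Lambda Q+br)br)$.
\end{proof}

In view of \eqref{qbounded}, we obtain in $\Omega$, for $t$ near $T$:
\begin{equation}\label{rough}
\la\lesssim T-t,\qquad\left|W-\frac{\Vt(y)}{r^2}\mathbf 1_{r\le\la^{2/3}}\right|\lesssim\frac1r,\qquad|W|\lesssim_\eta1\ \text{ for }\rho\ge\eta>0 .
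\end{equation}
We now show that regular solutions are proportional to $J$ near the bubble.

\begin{lemma}[Inner expansion]\label{inner}
There exist $B,\ell_0>0$ with the following property. Let $\ell=\log(R/\la(t_1))\ge\ell_0$, let $\cC=[t_1-2\ell^3R^2,t_1]\times[0,R]\subset\Omega$, and assume
\begin{equation}\label{static}
\ell^4R^2\sup_\cC|q|\le\la(t_1).
\end{equation}
Then for every regular solution $p$ on $\cC$, every $b\in\RR$ and $0<r\le R$,
\begin{equation}\label{innerest}
\left|\frac{\ell\,p(t_1,r)}{J(r/\la(t_1))}-b\right|\le\sup_{\cC\cap\{r=R\}}|p-b|+\frac B\ell\sup_\cC|p| .
\end{equation}
\end{lemma}

\begin{proof}
{\bf step 1} Slow variation. We work on $[t_1-D,t_1]$, where $D=\ell^3R^2$. As long as $\la(t)\le2\la(t_1)$, \eqref{xi} and \eqref{static} give $D|\la_t|\lesssim\la(t_1)/\ell$. By continuity, $\frac12\le\la(t)/\la(t_1)\le2$ on the whole interval. Lemma \ref{ubyq} then yields
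$$\Big|\frac{\la_t}\la\Big|+\Big|W-\frac{\Vt}{r^2}\Big|\lesssim\frac1{\ell^4R^2},$$
and therefore
\begin{equation}\label{LJ}
\cL[J(y)]=O\Big(\frac J{\ell^4R^2}\Big),\qquad\cL\Big[-\frac{\la^2}{R^2}J_1(y)\Big]=\frac J{R^2}\big(1+O(\ell^{-4})\big).
\end{equation}

{\bf step 2} Comparison. Normalize $\sup_\cC|p|=1$, let $\beta=\sup_{\cC\cap\{r=R\}}p$, and define
$$\bar p=\frac1\ell\left[\Big(\beta+\frac B\ell\Big)J(y)-\frac{\la^2}{\ell R^2}J_1(y)\right].$$
At $r=R$ we have $J=\ell+O(1)$ and $\la^2R^{-2}J_1\lesssim J$. So $\bar p\ge\beta$ there if $B$ is a large constant. For $\ell_0$ large, we also have $|\bar p|\le C_1$ for $r\le R$, and $\cL\bar p\ge J/(2\ell^2R^2)$ by \eqref{LJ}.

Let $\theta=(1+C_1)(t_1-t)^2/D^2$. Then $\bar p+\theta P(u)\ge p$ on the parabolic boundary, and
$$\cL[\bar p+\theta P(u)]\ge\frac J{2\ell^2R^2}+c_0\frac\theta{r^2}\mathbf 1_{r\le\la}-C\frac{\sqrt\theta}{\ell^3R^2}.$$
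For $y\ge1$ we have $J\gtrsim1$. For $y\le1$ we have $J\gtrsim y^2$, so the sum of the first two terms is $\gtrsim\sqrt\theta/(\ell R\la)$. In both cases the right hand side is nonnegative for $\ell_0$ large. Since $J_1\ge0$, we get $\ell p(t_1)\le(\beta+B/\ell)J$. The same bound for $-p$ gives \eqref{innerest}.
\end{proof}

\section{The self similar regime}\label{sec3}

We prove in this section that, at the parabolic scale, $q$ is asymptotic to a single eigenfunction of the free flow.

\subsection{The renormalized equation}

The operator $\cA=-\Delta+\frac12\rho\pa_\rho$ is self adjoint on $\cH=L^2(\frac12e^{-\rho^2/4}\rho\,d\rho)$, whose norm we denote by $\|\cdot\|$. The Laguerre polynomials
$$\phi_k(\rho)=\sum_{j=0}^k\binom kj\frac{(-\rho^2/4)^j}{j!},\qquad\cA\phi_k=k\phi_k,\qquad\phi_k(0)=1,$$
form an orthonormal basis, and $\phi_k$ has $k$ positive zeros, all simple. Let $\Pi_k$ be the orthogonal projection onto the span of $\phi_0,\dots,\phi_k$.

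We have $e^{-s\cA}F(\rho)=(e^{(1-e^{-s})\Delta}F)(e^{-s/2}\rho)$. For radial $F$ and $0<s\le1$, the Gaussian kernel gives
\begin{gather}
|e^{s\Delta}F|(\rho)\lesssim\frac{\|F\|_{L^1}}{\sqrt s\,(\sqrt s+\rho)},\qquad\|e^{-s\cA}F\|\lesssim\frac{\|F\|_{L^1}}{\sqrt s},\label{ker1}\\
\sup_{\rho\le1}|e^{s\Delta}F|\lesssim\frac{\|F\|}{\sqrt s}.\label{ker2}
\end{gather}
The first bound is obtained by averaging the kernel over circles, and the last one by Cauchy--Schwarz.

Let $p$ be a regular solution on $[t_1,T)\times[0,r_0]$. Assume that $|p|\le M$, and that $|\pa_rp|\le M$ for $r_0/2\le r\le r_0$, where $M>0$. Then $w(\tau,\rho)=\chi(2r/r_0)p(t,r)$ solves
\begin{equation}\label{eqw}
\pa_\tau w+\cA w=-F_1-F_2,\qquad F_1=(T-t)Wp\,\mathbf 1_{\rho\le1},
\end{equation}
where $F_2$ contains the rest of the potential and the cut off errors. By \eqref{rough} and the Gaussian weight,
\begin{equation}\label{F2}
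\|F_2\|\lesssim e^{-\tau}\|w\|+Me^{-\tau^2}.
\end{equation}

\begin{lemma}[Smallness of the flux]\label{flux}
Let $m(\tau)$ be the supremum of $|w|$ on $[\tau-\frac12,\tau]\times[0,1]$. If $\tau$ is large and $w$ is defined on $[\tau-1,\tau]$, then
\begin{equation}\label{F1}
\|F_1(\tau)\|_{L^1}\lesssim\frac{m(\tau)}\tau,\qquad m(\tau)\lesssim\sup_{[\tau-1,\tau]}\|w\| .
\end{equation}
\end{lemma}

\begin{proof}
The second bound is Lemma \ref{meanvalue}, used at each time $t'$ with $R=2\sqrt{T-t'}$. For the first, we apply Lemma \ref{inner} at time $t$ with $R=\la^{2/3}$ and $b=0$. Here $\ell=\frac13|\log\la|\gtrsim\tau$, the cylinder has duration $o(T-t)$, and \eqref{static} follows from \eqref{qbounded}. So $|p|\lesssim mJ(y)/\tau$ for $r\le\la^{2/3}$, and \eqref{rough} gives
$$\int_0^{\sqrt{T-t}}|Wp|\,r\,dr\lesssim\frac m\tau\int_0^\infty|\Vt|J\,\frac{dy}y+m\sqrt{T-t}\lesssim\frac m\tau .\qedhere$$
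\end{proof}

Let $Y(\tau)=\sup_{[\tau-1,\tau]}\|w\|+Me^{-\tau^2/2}$. For $0\le s\le1$, Duhamel's formula with \eqref{ker1}, \eqref{F2}, \eqref{F1} bounds $\|w(\tau+s)-e^{-s\cA}w(\tau)\|$ by $C\tau^{-1}(Y(\tau)+Y(\tau+1))$. For large $\tau$ we may absorb the last term, and we get
\begin{equation}\label{step}
\begin{gathered}
Y(\tau+1)\le2\|w(\tau)\|+\frac C\tau Y(\tau),\\
\sup_{0\le s\le1}\|w(\tau+s)-e^{-s\cA}w(\tau)\|\le\frac C\tau Y(\tau).
\end{gathered}
\end{equation}
To remove the delay, we introduce for integer $n$ the vector
$$X_n=\big(w(n),n^{-1/2}Y(n)\big)\in\cH\oplus\RR .$$
We let $\mathsf T=e^{-\cA}\oplus0$, and we extend $\Pi_k$ by zero on the second factor. Then $X_n\neq0$, and \eqref{step} implies
\begin{equation}\label{rec}
|X_{n+1}-\mathsf TX_n|\le Cn^{-1/2}|X_n| .
\end{equation}
Let $\nu_n^k=|X_n-\Pi_kX_n|/|\Pi_kX_n|\in(0,\infty]$. If $\nu_n^k\le K$ and $n\ge n(k,K)$, then \eqref{rec} and the spectral gap give
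\begin{equation}\label{cone}
|\Pi_kX_{n+1}|\ge e^{-k-\frac14}|\Pi_kX_n|,\qquad\nu_{n+1}^k\le\frac12\nu_n^k+C_{k,K}\,n^{-1/2}.
\end{equation}
The constants and the thresholds on $n$ do not depend on $p$ or $M$.

\subsection{Selection of a mode}

We first find a boundary across which no zero of $q$ can enter.

\begin{lemma}[A nonvanishing boundary]\label{boundary}
There exists $r_1\in I$, $r_1>0$, such that $q(t,r_1)\ne0$ for all $t<T$ close to $T$.
\end{lemma}

\begin{proof}
This is clear unless $q(T)\equiv0$, which we now assume. If $I=[0,\infty)$, Lemma \ref{backward} applies to $q$ outside any disc. It gives $q\equiv0$, so $u$ is stationary by \eqref{ut}, which is absurd.

Let $I=[0,1]$. Then $u(T)$ solves $r\pa_ru=g(u)$ with $u(T,0^+)=\pi$, and $g'(\pi)<0$ forces $u(T)\equiv\pi$. Hence $u(t,1)=\pi$ and $q(t,1)=\pa_ru(t,1)$. The function $u-\pi$ solves a linear parabolic equation with a Dirichlet condition at $r=1$. On each compact time interval, it does not vanish near $r=0$. By Lemma \ref{sturm}, its zero number is finite and drops whenever $\pa_ru(t,1)=0$. This happens finitely many times in $[t_0,T)$, and we take $r_1=1$.
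\end{proof}

Decreasing $r_0$ and increasing $t_0$, we assume $r_0<r_1$. From now on $w,Y,X_n,F_1,F_2$ refer to $p=q$, and
$$a_j(\tau)=\langle w(\tau),\phi_j\rangle .$$

\begin{proposition}[Dominant mode]\label{dominant}
There exists an integer $k\ge0$ such that $a=a_k$ does not vanish for large $\tau$, and
\begin{equation}\label{dom}
\frac{w(\tau)}{a(\tau)}\to\phi_k\ \text{ in }\cH,\qquad Y(\tau)\lesssim|a(\tau)| .
\end{equation}
\end{proposition}

\begin{proof}
{\bf step 1} Dichotomy. By \eqref{cone}, if $\liminf_n\nu_n^k<\infty$ then $\nu_n^k\to0$. Suppose that this happens for some $k$, and take the least one. Then $|\Pi_{k-1}X_n|=o(|X_n|)$ if $k\ge1$, so
$$X_n=a_k(n)\big[(\phi_k,0)+o(1)\big],\qquad|X_{n+1}|/|X_n|\to e^{-k}.$$
Now \eqref{step} gives $Y(n+1)\lesssim|X_n|$ and $w(n+s)=e^{-ks}a_k(n)(\phi_k+o(1))$ for $0\le s\le1$. This proves \eqref{dom}.

Otherwise $\nu_n^k\to\infty$ for all $k$. Then \eqref{rec} gives $|X_{n+1}|/|X_n|\to0$, so
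\begin{equation}\label{flat}
\|w(n)\|=o(e^{-jn})\qquad\text{for every }j .
\end{equation}
We assume \eqref{flat} and derive a contradiction.

{\bf step 2} Test solutions. By \eqref{six} and Lemmas \ref{boundary} and \ref{sturm}, for $t$ near $T$ the function $q/r^2$ has a constant number $N_0$ of zeros in $[0,r_1]$, all simple and interior. Let $k=N_0+1$. By density, there is a subspace $E\subset C_c^\infty((0,\infty))$ of dimension $k+1$ on which $\|\varphi-\Pi_k\varphi\|\le\|\Pi_k\varphi\|$.

Let $n_0$ be large. For $\varphi\in E$, let $p^\varphi$ be the regular solution on $[0,r_1]$ which vanishes at $r_1$ and equals $\varphi(\rho)$ at $\tau=n_0$. It exists up to time $T$ by \eqref{six}. By \eqref{qbounded}, $e^{Ct}P(u)$ is a supersolution. Together with interior estimates near $[r_0/2,r_0]$, this shows that $p^\varphi$ satisfies our assumptions with $M=C_E\|\varphi\|$, where $C_E$ does not depend on $n_0$. We denote by $w^\varphi,X_n^\varphi$ the associated quantities.

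Near the origin, $p^\varphi$ extends by zero to a regular solution for $\tau\le n_0$. The proof of Lemma \ref{flux} thus gives the flux bound $CM/\tau$ for all $\tau\ge n_0$. By Duhamel's formula,
$$|X_{n_0+1}^\varphi-\mathsf T(\varphi,0)|\lesssim C_E\,n_0^{-1/2}\|\varphi\| .$$
We fix $n_0$ so large that \eqref{cone} applies with $K=1$ at $n=n_0+1$, and then by induction at all later $n$. We obtain, uniformly in $\varphi\in E$ as $n\to\infty$,
\begin{equation}\label{test}
\|\Pi_kw^\varphi(n)\|\gtrsim e^{-(k+\frac14)n}\|\varphi\|,\qquad\|(1-\Pi_k)w^\varphi(n)\|=o\big(\|\Pi_kw^\varphi(n)\|\big).
\end{equation}

{\bf step 3} Counting zeros. By \eqref{test}, the linear map $\varphi\mapsto\Pi_kw^\varphi(n)$ is a bijection from $E$ onto the range of $\Pi_k$. Let $\varphi_n$ be the preimage of $e^{-(k+1)n}\phi_k$. Then $\varphi_n\to0$ in the finite dimensional space $E$. Hence, for large $n$, $(q+p^{\varphi_n})/r^2$ has exactly $N_0$ zeros in $[0,r_1]$ at $\tau=n_0$, all simple. It never vanishes at $r_1$, so it has at most $N_0$ zeros at all later times by Lemma \ref{sturm}. On the other hand, \eqref{flat} and \eqref{test} give
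$$e^{(k+1)n}\big(w(n)+w^{\varphi_n}(n)\big)\to\phi_k\qquad\text{in }\cH .$$
So $q+p^{\varphi_n}$ changes sign at least $k=N_0+1$ times at $\tau=n$, a contradiction.
\end{proof}

\subsection{Control of the other modes}

By \eqref{F2}, \eqref{F1} and \eqref{dom},
\begin{equation}\label{forcing}
\sup_{\rho\le1}|q|\lesssim|a|,\qquad\|F_1\|_{L^1}\lesssim\frac{|a|}\tau,\qquad\|F_2\|\lesssim e^{-\tau}|a| .
\end{equation}
Projecting \eqref{eqw}, we get $a_j'=-ja_j+O(|a|/\tau)$ for $j\le k$. In particular,
\begin{equation}\label{arough}
\frac{a'}a=-k+O\Big(\frac1\tau\Big),\qquad\log|a|=-k\tau+O(\log\tau).
\end{equation}

\begin{lemma}[Pointwise expansion]
For $0<\rho\le1$ and $\tau$ large,
\begin{equation}\label{point}
q=a(\tau)\left[\phi_k(\rho)+O\Big(\frac{1+|\log\rho|}\tau\Big)\right].
\end{equation}
\end{lemma}

\begin{proof}
For $j<k$ we have $e^{j\tau}a_j\to0$. Integrating from infinity and using \eqref{arough},
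$$|a_j(\tau)|\lesssim\int_\tau^\infty e^{j(s-\tau)}\frac{|a(s)|}s\,ds\lesssim\frac{|a(\tau)|}\tau .$$
By \eqref{step} and \eqref{arough}, $\nu=\|w-\Pi_kw\|/|a|$ satisfies $\nu(\tau+1)\le\frac12\nu(\tau)+C/\tau$. Hence
\begin{equation}\label{L2}
\|w-a\phi_k\|\lesssim\frac{|a|}\tau .
\end{equation}
We now write Duhamel's formula on $[\tau-1,\tau]$. By \eqref{ker2}, \eqref{arough} and \eqref{L2}, the free term is $a(\tau)(\phi_k+O(1/\tau))$ for $\rho\le1$. By \eqref{ker1}, \eqref{ker2} and \eqref{forcing}, the source contributes at most
$$C\frac{|a|}\tau\int_0^1\frac{ds}{\sqrt s\,(\sqrt s+\rho)}\lesssim\frac{|a|}\tau(1+|\log\rho|).\qedhere$$
\end{proof}

\section{Closing the modulation equations and proof of Theorem \ref{thm1}}\label{sec4}

We now match the inner and the self similar expansions. We set $L=k+1$.

\subsection{The blow up rate}

{\bf step 1} Sign of $a$ and rough size of $\la$. Let $\sigma$ be the sign of $a$, and let $0<\alpha<1$. For $t$ near $T$, we apply Lemma \ref{speed} with $R=\sqrt{T-t}/\tau$ and $b=|a(\tau)|/2$. Its assumptions follow from Proposition \ref{onebubble}, \eqref{rough}, \eqref{forcing} and \eqref{point}. Together with \eqref{xi}, it gives
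$$\tfrac14|a|\la^\alpha\le-\sigma\la_t\lesssim|a| .$$
Since $\la$ is positive and tends to $0$, we must have $\sigma=1$. By \eqref{arough}, $\int_t^Ta\,dt'\simeq a(T-t)$. Integration thus yields
\begin{equation}\label{lrough}
\la\lesssim a(T-t)\lesssim_\alpha\la^{1-\alpha}.
\end{equation}
As $\alpha$ is arbitrary, $\log\la=-(L+o(1))\tau$.

\medskip
{\bf step 2} Matching. We apply Lemma \ref{inner} at time $t$ with
$$p=q,\qquad b=a(\tau),\qquad R=\tau^{-3}\sqrt{\la/a}.$$
Let $\rho_R=R/\sqrt{T-t}$. By step 1,
$$\rho_R\lesssim\tau^{-3},\qquad|\log\rho_R|=o(\tau),\qquad\ell=-\tfrac12\log(a\la)-3\log\tau\simeq\tau .$$
The cylinder has duration $O(\tau^{-3}(T-t))$, and $|q|\lesssim a(\tau)$ on it. Since $\ell^4R^2a\lesssim\tau^{-2}\la$, \eqref{static} holds. By \eqref{point}, $q=a(\tau)(1+O(|\log\rho_R|/\tau))$ on the side $r=R$. Therefore
$$q=\frac a\ell J(y)\left[1+O\Big(\frac{|\log\rho_R|}\tau\Big)\right]\qquad\text{for }r\le R .$$
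By \eqref{mod}, $-\la_t\simeq a/\tau$, and hence
\begin{equation}\label{lsize}
\la\simeq\frac{a(T-t)}\tau,\qquad|\la_t|\simeq\frac\la{T-t}.
\end{equation}
Consequently $\rho_R\simeq\tau^{-7/2}$, and $2\ell=(2L-1)\tau+O(\log\tau)$ by \eqref{arough}. The expansion improves to
\begin{equation}\label{match}
q=\frac{2a}{(2L-1)\tau}J(y)\left[1+O\Big(\frac{\log\tau}\tau\Big)\right]\qquad\text{for }\rho\le\rho_R .
\end{equation}

{\bf step 3} The law of $a$. Note that $\la^{2/3}\le R$, and that $\phi_ke^{-\rho^2/4}=1+O(e^{-\tau/3})$ for $r\le\la^{2/3}$. We compute from \eqref{rough}, \eqref{match} and \eqref{Jinf}:
\begin{align*}
\langle F_1,\phi_k\rangle&=\frac12\int_0^{\sqrt{T-t}}Wq\,\phi_ke^{-\rho^2/4}\,r\,dr
=\frac12\int_0^{\la^{2/3}}\Vt(y)\,q\,\frac{dr}r+O(ae^{-\tau/3})\\
&=\frac a{(2L-1)\tau}\left[1+O\Big(\frac{\log\tau}\tau\Big)\right].
\end{align*}
With \eqref{eqw} and \eqref{mod}, we arrive at the modulation equations
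$$\frac{a'}a=-k-\frac1{(2L-1)\tau}+O\Big(\frac{\log\tau}{\tau^2}\Big),\qquad-\la_t=\frac a{(2L-1)\tau}\left[1+O\Big(\frac{\log\tau}\tau\Big)\right].$$
The error in the first one is integrable. So there exists $a_\infty>0$ such that
\begin{equation}\label{asharp}
a(\tau)=a_\infty e^{-k\tau}\tau^{-\frac1{2L-1}}\left[1+O\Big(\frac{\log\tau}\tau\Big)\right].
\end{equation}
Integrating the second one on $[t,T)$ gives \eqref{law}, with $a_\infty=L(2L-1)c$.

\subsection{The asymptotic profile and the zeros of $q$}

{\bf step 1} The outer zone. The polynomial $\Phi_k(t,r)=(T-t)^k\phi_k(\rho)$ solves the heat equation, and $\Phi_k(T,r)=(-r^2/4)^k/k!$. We claim that, as $r\to0$ and uniformly for $0\le T-t\le r^2$,
\begin{equation}\label{outer}
q(t,r)=a_\infty|\log r^2|^{-\frac1{2L-1}}\left[\Phi_k(t,r)+o(r^{2k})\right].
\end{equation}
Let $t_r=T-2r^2$ and $\tau_r=-\log(2r^2)$. We write Duhamel's formula for the truncation of $q$ on $[t_r,t]$, in the original variables, relative to the operator $\pa_t-\Delta+W\mathbf 1_{\rho>1}\mathbf 1_\Omega$. This potential is bounded, so the kernel is the heat kernel times $1+O(r^2)$.

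By \eqref{L2} and \eqref{ker2}, the data at time $t_r$ contribute
$$a(\tau_r)\left[(2r^2)^{-k}\Phi_k(t,r)+O(1/\tau_r)\right].$$
By \eqref{ker1}, \eqref{forcing} and \eqref{asharp}, the source $Wq\mathbf 1_{\rho\le1}$ contributes at most
$$C\frac{a(\tau_r)}{\tau_r}\int_{t_r}^t\frac{dt'}{r\sqrt{t-t'}}\lesssim\frac{a(\tau_r)}{\tau_r}.$$
The cut off errors contribute less than any power of $r$. Now \eqref{outer} follows from \eqref{asharp}.

\medskip
{\bf step 2} Proof of (ii). By \eqref{smooth}, \eqref{qbounded} and \eqref{xi}, $\xi=u-Q(y)$ is uniformly Lipschitz. Away from the origin it converges smoothly to $u^*=u(T)-\pi$. The local convergence statements follow. If the energy is finite, the local energy inequality shows that the energy outside a large disc is small uniformly on $[T/2,T)$. This gives convergence in $L^2$.

Since $|u^*|\lesssim r$, the definition of $q$ gives $\pa_r(ru^*)=rq(T,r)+O(r)\,ru^*$. With \eqref{outer}, this yields
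$$u^*(r)=(1+o(1))\frac{r\,q(T,r)}{2L},$$
which is \eqref{body}.

\medskip
{\bf step 3} Proof of (iii). Let $\eta$ be small. By \eqref{match} and \eqref{point}, $q>0$ for $0<\rho\le\eta$. By \eqref{outer}, $q\neq0$ for $\rho\ge1/\eta$ and $r\le r_2$. On $[\eta,1/\eta]$, \eqref{dom} and parabolic regularity give $w/a\to\phi_k$ in $C^1$. So $q$ has exactly $k=L-1$ zeros in $(0,r_2]$. Theorem \ref{thm1} is proved.\qed

\section{Proof of Theorem \ref{thm2}}\label{sec5}

In this section $u$ is a blow up solution with the sign of Theorem \ref{thm1}. The opposite sign is covered by the symmetry $u\mapsto-u$.

\subsection{Stability of the first rate}

Assume $L=1$.

\smallskip
{\bf step 1} Monotonicity in $r$. We claim that for $r_2$ small and $t\le T$ close to $T$,
\begin{equation}\label{mono}
\pa_ru\ge\frac q{10}>0\qquad\text{on }(0,r_2].
\end{equation}
We know that $q>0$ there, also at $t=T$ by \eqref{outer}, and it suffices to treat $t<T$. Since $\pa_ru=q$ at a zero of $u$, we have $u>0$. So \eqref{mono} is clear where $u\le\pi$.

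Let $u(t,r)>\pi$. If $\rho\le1$, then \eqref{xi} gives $ar\gtrsim\pi-Q(y)\gtrsim(1+y)^{-1}$. Hence $\rho\gtrsim\tau^{-1/2}$ in all cases, by \eqref{lsize}. The expansions \eqref{point}, \eqref{match}, \eqref{asharp} and \eqref{outer} with $k=0$ then give
$$q(t,r')\le\tfrac32q(t,r)\qquad\text{for }r'\le r .$$
Where $u\ge\pi$, the difference $u-\pi$ is small, so $\frac9{10}(u-\pi)\le-g(u)\le\frac{11}{10}(u-\pi)$. There we have $\pa_r[r^{9/10}(u-\pi)]\le r^{9/10}q$. Integrating from the last point where $u=\pi$, we get $u-\pi\le\frac{15}{19}rq$ at $(t,r)$. Thus $-g(u)/r\le\frac9{10}q$, and \eqref{mono} follows.

\medskip
{\bf step 2} Comparison. For $t_1$ close to $T$, consider the solution
$$\underline u(t,r)=u\Big(t_1+\frac{t-t_1}4,\frac r2\Big),$$
which blows up at $t_1+4(T-t_1)$. At time $t_1$, the functions $(u-\underline u)/r$ and $q/r^2$ are positive on $[0,r_2]$, by \eqref{mono} and \eqref{match}. Moreover $u(T,r_2)>u(T,r_2/2)$ and $q(T,r_2)>0$.

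Let $\tilde u$ be the solution with data $\tilde u_0\in\cD$ uniformly close to $u_0$. The bounds \eqref{smooth} at $r=r_2$ hold uniformly for such solutions, from time $T/2$ and as long as they exist. We fix $t_1$ close enough to $T$, and then use Lemma \ref{continuity}. If $\|\tilde u_0-u_0\|_{L^\infty}$ is small, the inequalities
$$\tilde u\ge\underline u,\qquad\tilde q/r^2>0$$
hold on $[0,r_2]$ at time $t_1$, and at $r=r_2$ as long as $\tilde u$ and $\underline u$ exist. By the maximum principle, they persist on $[0,r_2]$. The first one forces $\tilde u$ to blow up. The second one gives $\tilde u_0\in\cB_1$, by Theorem \ref{thm1}(iii). This proves Theorem \ref{thm2}(i).

\subsection{Instability of the excited rates}

Let $u^s$ be the solution with data $u_0+s\zeta$, and let $T(s)\le\infty$ be its life time. These solutions increase with $s$. Since $\pa_ru(t,0)\to+\infty$,
\begin{equation}\label{Tmono}
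T(s)\le T\qquad\text{for }s\ge0 .
\end{equation}

\begin{proposition}[Infinite slope of the blow up time]\label{slope}
Assume $L\ge2$. For every $K>0$ and all small enough $\delta>0$, we have $T(s)\le T-K\delta$ for all $s\ge\delta$.
\end{proposition}

\begin{proof}
The function $z=\pa_su^s_{|s=0}$ solves $\cM z=0$, where $\cM=\pa_t-\Delta+f'(u)/r^2$. By the strong maximum principle in $\RR^4$, $z/r>0$ in $\Omega$. We compare both $z$ and $\pa_tu$ with the weight
$$\Theta(t,r)=r+\frac{T-t}\tau\,\frac r{\la^2+r^2}.$$

{\bf step 1} Lower bound on $z$. We claim that for some $c_1>0$,
\begin{equation}\label{zlow}
z\ge c_1\Theta\qquad\text{near }(T,0).
\end{equation}
For $y\ge1$, \eqref{xi} gives $|f'(u)-1|\lesssim y^{-2}+r^2$. Let $z_1=r+r^2-B_1\la$. In the zone $B_1\la/2\le r\le r_3$,
$$\cM z_1\le B_1|\la_t|-3-\frac{B_1\la}{r^2}+C\Big(\frac{\la^2}{r^3}+r\Big)\le0,$$
provided $B_1$ is large, $r_3$ is small and $t$ is near $T$. On the inner boundary $z_1\le0$. On the outer boundary $z\gtrsim1$, because the coefficients of $\cM$ are bounded near $r_3$ up to time $T$. By comparison,
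\begin{equation}\label{zr}
z\gtrsim r\qquad\text{for }2B_1\la\le r\le r_3 .
\end{equation}

Next let $\Gamma=2\Lambda Q\int_0^yJ/\Lambda Q\,dx\ge0$. Then $A\Gamma=-2J$, so
$$\Big(-\Delta+\frac{f'(Q)}{y^2}\Big)\Gamma=A^*A\Gamma=-\Lambda Q,\qquad\Gamma+|\Lambda\Gamma|\lesssim y^2\log(2+y)\Lambda Q .$$
For small $\eta>0$, consider in the zone $\rho^2\le\eta/\tau$ the function
$$z_2=\frac1\tau\left[\eta\,\frac{T-t}\la\,\Lambda Q(y)+\la\Gamma(y)\right].$$
In this zone $\la(\Gamma+|\Lambda\Gamma|)\lesssim\eta(T-t)\Lambda Q/\la$. By \eqref{point}, \eqref{lsize} and \eqref{match}, $|q|\lesssim\frac\la{T-t}\log(2+y)$ for $\rho\le1$. Hence \eqref{pot}, with $R=\max(r,2\la)$, gives $r^{-2}|f'(u)-f'(Q)|\lesssim(T-t)^{-1}$. Using \eqref{lsize} for the time derivatives, we find
$$\cM z_2\le\frac{\Lambda Q}{\tau\la}(-1+C\eta)\le0 .$$
On the boundary $\rho^2=\eta/\tau$ we have $z_2\lesssim r\lesssim z$, by \eqref{zr}. So $z\gtrsim z_2$ in the zone. Together with \eqref{zr}, this gives \eqref{zlow}.

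\medskip
{\bf step 2} Upper bound on $\pa_tu$. We claim that
\begin{equation}\label{utsmall}
\pa_tu=o(\Theta)\qquad\text{as }(t,r)\to(T,0).
\end{equation}
This is where $L\ge2$ is used: by \eqref{asharp}, $a\lesssim(T-t)\tau^{-1/3}$. We estimate the right hand side of \eqref{ut} in three zones.

For $r\le\la$, \eqref{match} and \eqref{qorigin} give $|\pa_tu|\lesssim ar/(\tau\la^2)=o(\Theta)$.

For $\la\le r\le\frac12\sqrt{T-t}$, we combine \eqref{point} and \eqref{match} into
$$q=\frac{2a}{(2L-1)\tau}J(y)\left[1+O\Big(\frac{\log\tau}\tau+\rho^2\Big)\right]\qquad\text{for }\rho\le1 .$$
On $\cC=[t-r^2,t]\times[r/2,2r]$, the quantities $a/\tau$ and $\la$ vary by factors $1+O(\rho^2)$, while $J\lesssim\tau$ varies by $O(1)$. So the oscillation of $q$ on $\cC$ is $O(a\tau^{-1}\log\tau+a\rho^2)$. By Lemma \ref{ubyq}, $(r^2|W|+|1+g'(u)|)|q|\lesssim a/\tau$ on $\cC$. The interior gradient estimate for the heat equation gives
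$$|\pa_tu|\lesssim\frac ar\Big(\frac{\log\tau}\tau+\rho^2\Big)\lesssim\frac{\log\tau}{\tau^{1/3}}\,\Theta .$$

For $r\ge\frac12\sqrt{T-t}$, $W$ is bounded on $\cC$, and $|q|\lesssim r^2|\log r|^{-1/3}$ there by \eqref{forcing} and \eqref{outer}. Hence $|\pa_tu|\lesssim r|\log r|^{-1/3}$, and \eqref{utsmall} is proved.

\medskip
{\bf step 3} Comparison with a time translate. Choose $\bar r$ small and then $t_1$ with $T-t_1\ll\bar r^2$, so that \eqref{zlow} and $|\pa_tu|\le c_1\Theta/(16K)$ hold on $[t_1,T)\times[0,2\bar r]$, and $\Theta(t,\bar r)\le2\bar r$. The function $u^s(t_1)/r$ is differentiable at $s=0$ in $L^\infty$. So for small $\delta$,
$$u^\delta(t_1)-u(t_1)\ge\tfrac12c_1\delta\,\Theta(t_1)\ge u(t_1+K\delta)-u(t_1)\qquad\text{on }[0,2\bar r].$$

Let $s\ge\delta$. We may assume $T(s)>t_1$. On $[\bar r/2,2\bar r]$, the difference $u^s-u\ge0$ solves a heat equation with potential $O(\bar r^{-2})$, and it is at least $\frac14c_1\delta\bar r$ at time $t_1$. Since $T-t_1\ll\bar r^2$, we get for $t_1\le t<\min(T(s),T-K\delta)$:
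$$(u^s-u)(t,\bar r)\ge\tfrac18c_1\delta\bar r\ge u(t+K\delta,\bar r)-u(t,\bar r).$$
By comparison, $u^s(t)\ge u(t+K\delta)$ on $[0,\bar r]$ for these times. Thus $\pa_ru^s(t,0)\ge\kappa/\la(t+K\delta)$, which forces $T(s)\le T-K\delta$.
\end{proof}

We can now prove Theorem \ref{thm2}(ii). Let $u_0\in\cD$ be arbitrary, and consider the bounded nonincreasing function
$$\widehat T(s)=\sup_{s'\ge s}\arctan T(s').$$
Suppose that $u^s$ blows up with $\pa_ru^s(t,0)\to+\infty$ and $L\ge2$. Then $\widehat T(s)=\arctan T(s)$ by \eqref{Tmono}, and the right derivative of $\widehat T$ at $s$ is $-\infty$ by Proposition \ref{slope}. A monotone function has a finite derivative almost everywhere, so these $s$ form a null set. The other sign follows from the symmetry $(u,s)\mapsto(-u,-s)$.

Finally, if $u_0\in\cB$, then \eqref{Tmono} shows that $u_0+s\zeta\in\cB$ for all $s$ of one sign. Almost all of these data lie in $\cB_1$. Theorem \ref{thm2} is proved.\qed

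\appendix

\section{Proof of Lemma \ref{barriers}}\label{appA}

{\bf step 1} The supersolution. Write $P=e^\omega$. By \eqref{eq}, $r^2\cL[P(u)]=P(u)\,G(u,r\pa_ru)$, where
$$G(u,z)=-\omega'gg'-(\omega''+\omega'^2)z^2+(1+g')^2-g''z .$$
For an $\e_0$-bubble, $(u,r\pa_ru)$ lies within $O(\e_0)$ of the arc $\{(u,g(u)):0\le u\le\pi\}$, and $\pi-u\gtrsim1$ for $r\le\la$. So it suffices to find $\omega\in C^\infty([0,\pi])$ such that, near this arc,
\begin{equation}\label{Gpos}
G(u,z)\gtrsim(u-\pi)^2+z^2 .
\end{equation}
Here $\omega$ is extended to a smooth compactly supported function, and a constant is added at the end to ensure $P\ge1$.

We look for $\omega$ in the form $g\omega'=1/l-1-g'$, with $l>0$ on $[0,\pi)$. A direct computation gives
$$G(u,g(u))=\frac{\mathsf Dl-1}{l^2},\qquad\mathsf Dl=gl'+2(1+g')l .$$
We have $\mathsf D(g^{-2})=2g^{-2}$. The function $l_0$ defined by $l_0(Q(y))=4J/(y\Lambda Q)$ is smooth and positive on $[0,\pi)$. It satisfies $\mathsf Dl_0=2$, $l_0(0)=\frac12$, and $l_0=O(|\log(\pi-u)|)$ near $\pi$. For $0<\eta\ll\delta\ll1$, let
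$$l=\Big[1-\chi\Big(\frac{\pi-u}\eta\Big)\Big]l_0+\delta\,\frac{1-\chi(u)}{g^2}.$$
For $\pi-u\ge2\eta$ we have $\mathsf Dl\ge2$, since $\chi'\le0$. For $\pi-u\le2\eta$ we have $\mathsf Dl\ge2\delta g^{-2}-C|\log\eta|\ge2$. So $G(u,g(u))>0$ on $[0,\pi)$.

Since $l(0)=\frac12$, $\omega$ is smooth at $0$. Near $\pi$, $\omega'=g/\delta-(1+g')/g$ is smooth, with $\omega'(\pi)=0$ and $-\omega''(\pi)=\delta^{-1}+O(1)$. Near $(\pi,0)$,
$$G=-\omega''(\pi)\big[(u-\pi)^2+z^2\big]-g'''(\pi)(u-\pi)z+O(|u-\pi|^3+|z|^3).$$
The quadratic part is positive definite for small $\delta$, and \eqref{Gpos} follows by compactness.

\medskip
{\bf step 2} The subsolution. Choose a smooth $F>0$ on $(0,\infty)$, equal to $y^2$ near $0$ and to $-\Ht y^\alpha=(\alpha^2-\Vt)y^{\alpha-2}$ for large $y$. Then $\psi_0=J+\mathcal IF$ satisfies $\psi_0\ge J$, $\psi_0=J+O(y^4)$ at the origin, and $\Ht\psi_0=-F$.

For large $y$, the difference $h=\psi_0-y^\alpha$ is in the kernel of $\Ht$, so $|h|+|\Lambda h|\lesssim\log y$. Let $\psi=y^\alpha+\chi(y/y_1)h$ with $y_1$ large. The cut off creates an error $O(y^{-2}\log y)=o(F)$. Thus $\psi>0$ and $\Ht\psi\le-2c_\alpha\psi/(1+y^2)$ for some $c_\alpha>0$. Finally,
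$$\cL S=\la^{\alpha-2}\left[\Ht\psi+\la\la_t(\alpha\psi-\Lambda\psi)\right]+\Big(W-\frac{\Vt}{r^2}\Big)S .$$
The function $\alpha\psi-\Lambda\psi$ is $O(\psi)$ and vanishes for large $y$. So \eqref{sub} holds when $\e_\alpha$ is small.\qed

\section{Parabolic tools}\label{appB}

\begin{lemma}[Regularity for small range]\label{epsreg}
There exists $\e_*>0$ such that, if a smooth solution of \eqref{eq} satisfies $|u|\le\e_*$ on $[-6,0]\times[0,1]$, then $v=u/r$ and all its derivatives in $\RR\times\RR^4$ are bounded on $[-1,0]\times\{r\le\frac12\}$, by constants independent of $u$.
\end{lemma}

\begin{proof}
For small $\e_*$ we have $f(u)/u\ge\frac12$. Then $\e_*[\sqrt r+\frac14(-2-t)_+]$ is a supersolution of $\pa_t-\Delta+\frac{f(u)}{ur^2}$, so $|v|\lesssim r^{-1/2}$ for $t\ge-2$. The right hand side of \eqref{eqv} is thus bounded in $L^\infty_tL^{5/2}$ on the unit ball of $\RR^4$. Since $\frac52>2$, the linear heat estimates bound $v$ locally, and then its derivatives.
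\end{proof}

\begin{lemma}[Continuity in the uniform norm]\label{continuity}
Let $0<t_1<T$. If $\tilde u_0\in\cD$ tends to $u_0$ uniformly, then $\tilde u$ eventually exists beyond $t_1$, and $\tilde u(t_1)/r\to u(t_1)/r$ in $C^\infty_{loc}$ as functions in $\RR^4$.
\end{lemma}

\begin{proof}
The difference $h=\tilde u-u$ solves a heat equation with potential $r^{-2}\int_0^1f'(u+sh)\,ds$. For $t\le t_1$, and as long as $|h|$ is small, this potential is positive near the origin, hence bounded from below. By continuity, $\|h(t)\|_{L^\infty}\le e^{Ct}\|h(0)\|_{L^\infty}$ for $t\le t_1$ as long as $\tilde u$ exists. Lemma \ref{epsreg}, suitably rescaled, then excludes blow up and bounds all derivatives at time $t_1$. We conclude by compactness.
\end{proof}

We finally state the two results quoted in Section \ref{sec3}.

\begin{lemma}[Zero number, \cite{Ang,CP}]\label{sturm}
Let $h\not\equiv0$ be a smooth radial solution of $\pa_th=\Delta_{\RR^n}h+Vh$ for $t_1\le t\le t_2$, on a closed ball or annulus, with $V$ radial and bounded. Assume that on each boundary sphere $h$ vanishes either for all times or for none. Then the number of radii at which $h(t)$ vanishes is finite and nonincreasing for $t>t_1$. It drops strictly across any time at which $h$ and $\pa_rh$ have a common zero.
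\end{lemma}

\begin{lemma}[Backward uniqueness, \cite{ESS}]\label{backward}
Let $h$ be smooth and bounded on $[t_1,T]\times\{x\in\RR^2:|x|\ge R\}$, with $|\pa_th-\Delta h|\le C(|h|+|\nabla h|)$. If $h(T)\equiv0$, then $h\equiv0$.
\end{lemma}

\end{document}
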